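\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\symp}{Symp}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\im}{Im}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F_2}
\newcommand{\cS}{\mathcal S}
\newcommand{\w}{\mathbf w}

\title{Symplectic monodromy for symmetric products of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The mapping class group of a closed surface $\Sigma$ of genus $g\geq3$ acts, up to symplectic isotopy, on $\sym^n(\Sigma)$. We determine the kernel of this action for every $n$ and every K\"ahler class $\eta+\lambda\theta$ with $\lambda>0$. It is trivial when $n\leq 2g-3$, and is the Johnson kernel when $n\geq 2g-2$. The action up to smooth isotopy is never faithful when $n\geq 3$.
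\end{abstract}
\maketitle

\section{Introduction}

A surface bundle has relative symmetric products, and these are bundles of symplectic manifolds. Salamon \cite{Sal} and Perutz \cite{Pe1,Pe2} use them to study fibred three- and four-manifolds. Our goal is to find out how much of the original monodromy survives this passage. In low degrees all of it does, although smooth topology cannot see this. From degree $2g-2$ onwards, exactly the subgroup generated by separating Dehn twists is lost.

\subsection{The monodromy homomorphism}
Let $\Sigma$ be a closed oriented surface of genus $g\geq3$, with mapping class group $\Gamma_g$. A complex structure $j$ makes $\sym^n(\Sigma)$ a projective manifold. It carries two standard classes \cite{ACGH}:
\begin{itemize}
\item the ample class $\eta$, dual to the divisor $D_z=z+\sym^{n-1}(\Sigma)$;
\item the pullback $\theta$ of the principal polarisation of the Jacobian.
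\end{itemize}
Fix $\lambda\geq0$ and a K\"ahler form $\omega$ in the class $\eta+\lambda\theta$. An element $\phi\in\diff^+(\Sigma)$ induces an isomorphism, still written $\phi$, from the K\"ahler manifold defined by $(j,\omega)$ to that defined by $(\phi_*j,\phi_*\omega)$. The space of such pairs is contractible, so Moser's argument gives a second identification of these symplectic manifolds, unique up to isotopy. Comparing the two defines
\[ \kappa_{n,\lambda}\colon \Gamma_g\to\pi_0\symp(\sym^n(\Sigma),\omega). \]
This is the homomorphism of \cite[Section 1.1]{Pe2}, taken modulo symplectic rather than Hamiltonian isotopy.

\begin{TheoremA}
If $1\leq n\leq 2g-3$ and $\lambda\geq0$, then $\kappa_{n,\lambda}$ is injective.
\end{TheoremA}

The bound is sharp. Recall that the \emph{Johnson kernel} $\mathcal K_g\subset\Gamma_g$ is generated by the Dehn twists along separating curves.

\begin{TheoremB}
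If $n\geq 2g-2$ and $\lambda>0$, then $\ker\kappa_{n,\lambda}=\mathcal K_g$.
\end{TheoremB}

\begin{TheoremC}
If $n\geq3$, the kernel of $\Gamma_g\to\pi_0\diff(\sym^n(\Sigma))$ contains a non-abelian free group.
\end{TheoremC}

The canonical class of $\sym^n(\Sigma)$ is $(g-1-n)\eta+\theta$, so we have the following special case.

\begin{Cor}
Let $3\leq n\leq g-2$. The family of canonically polarised manifolds $\sym^n(C)$, over the moduli stack of smooth curves of genus $g$, has injective symplectic monodromy and non-injective smooth monodromy.
\end{Cor}

We do not determine the kernel when $\lambda<0$, nor when $\lambda=0$ and $n\geq 2g-2$.

The corresponding question for moduli spaces of rank two bundles was asked by Dostoglou and Salamon \cite{DS}. Faithfulness was proved there by Smith \cite{Smi} in genus two and by Daemi and Scaduto \cite{DaSc} in general. For closed symmetric products with $n\geq2$, I know of no earlier faithfulness theorem. The nearest results are those of Lipshitz, Ozsv\'ath and Thurston \cite{LOT} and of Clarkson \cite{Cla}, which detect mapping classes by bordered or Heegaard Floer homology. Those theories depend on a divisor $D_z$, which a symplectic isotopy of $\sym^n(\Sigma)$ need not preserve. Lekili \cite{Lek} compares Perutz's invariants with Heegaard Floer homology in extremal $\mathrm{Spin}^c$-structures. That is close in spirit to our argument, but we do not use it. Free groups of smoothly trivial symplectic mapping classes were obtained by Keating \cite{Kea} from Dehn twists in Lagrangian spheres.

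\subsection{Plan of the paper}
The idea we take from Perutz is to pass between symmetric products of adjacent degrees through a circle bundle, and to do so in families. He associates with a curve $c\subset\Sigma$ a hypersurface in $\sym^m(\Sigma)$ which fibres in circles over the $(m-1)$st symmetric product of the surgered surface. We need only the case in which $c$ bounds a tiny disc about a point $z$, so that the circle bundle surrounds $D_z\cong\sym^{m-1}(\Sigma)$.
\begin{itemize}
\item An isotopy in the \emph{closed} manifold $D_z$ lifts to one in the \emph{complement} of $D_z$ (Section \ref{transport}).
\item In the complement of such divisors, Floer theory is elementary and computes sutured Floer homology (Section \ref{floer}).
\item A pants decomposition has $2g-2$ pieces. When $n\leq 2g-3$, two different choices of $n$ pieces give disjoint subsets of $\sym^n(\Sigma)$. Lifting $2n$ times, we show that an element of $\ker\kappa_{n,\lambda}$ forces a sutured Floer group of $\Sigma\times[0,1]$ to vanish. For a high power of a pseudo-Anosov class the sutured manifold is taut, which is a contradiction (Section \ref{pants}).
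\end{itemize}
We never count holomorphic curves in a closed symmetric product, so spheres of negative Chern number cause no difficulty. Theorems B and C are proved in Section \ref{kernels}.

\section{Transport in relative symmetric products}\label{transport}

A smooth path $(j_t)_{t\in[0,1]}$ of complex structures, always taken constant near its ends, defines a smooth bundle $\cS^m\to[0,1]$ with fibres $\sym^m(\Sigma,j_t)$. We use $D_z$ also for the relative divisor, and put $D_\w=\bigcup_{w\in\w}D_w$ for a finite set $\w$. This divisor has normal crossings. For sets $C$, $C'$ of effective divisors, $C+C'$ denotes the set of sums. Our convention is $d^cf=-df\circ J$.

\begin{Defn}
A {\bf transport form} on an open subset of $\cS^m$ is a closed two-form which tames the complex structure of each fibre. Its {\bf horizontal field} is the vector field $Z$ in its kernel with $dt(Z)=1$.
\end{Defn}

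Where it is defined, the flow of $Z$ maps fibres to fibres symplectically. We call it \emph{transport}, and we call the set swept out by a subset of a fibre the \emph{trace} of that subset. A smooth path of cohomologous taming symplectic forms extends to a transport form. Two extensions differ by $\beta_t\wedge dt$, with $\beta_t$ closed on each fibre.

\subsection{Adding small circles}
Given distinct points $z_1,\dots,z_r$, we regard $\cS^k$ as a sub-bundle of $\cS^{k+r}$ by adding $z_1+\dots+z_r$. Transport forms restrict to transport forms.

\begin{Lem}\label{lift}
Let $\Omega$ be a transport form on an open set $W\subset\cS^{k+r}$. Let $C$ be a compact subset of an end fibre of $W\cap\cS^k$, consisting of degree $k$ divisors which contain no $z_i$. Suppose that the restriction of $\Omega$ transports $C$ to a set $C'$ in the other end fibre, and let $O$ be a neighbourhood of $C'$ in $W$.

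Then there are a function $H$ on $W$, and arbitrarily small circles $c_i$ centred at $z_i$ in given charts, such that $\Omega+dH\wedge dt$ transports $C+c_1+\dots+c_r$ into $O$ across the whole interval, with trace disjoint from every $D_{z_i}$.
\end{Lem}

\begin{proof}
Take $r=1$, so that $\cS^k=D_{z_1}$. Let $Z$ be the horizontal field of $\Omega|D_{z_1}$. Along $D_{z_1}$ the one-form $\iota_Z\Omega$ is conormal. It therefore equals $dH$ there, for some $H$ vanishing on $D_{z_1}$. Then
\[\iota_Z(\Omega+dH\wedge dt)=0\quad\text{along } D_{z_1}.\]
So the new transport preserves $D_{z_1}$ and induces the given transport on it. When $c_1$ is small, $C+c_1$ is close to $C+z_1$ and disjoint from $D_{z_1}$. Its trace therefore exists, stays close to that of $C+z_1$, and misses $D_{z_1}$.

In general, add the points one at a time, extending the function already found to the next bundle. The previous trace is compact and misses the previous divisors. The new trace also misses them if the new circle is small enough.
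\end{proof}

\subsection{Inflation}
Transport in $\cS^m\setminus D_\w$ may run into $D_\w$. We prevent this by a variant of the completion of a Stein manifold \cite{EG}. Let $\w\neq\emptyset$. Choose a fibrewise positive metric on $\mathcal O(D_\w)$, and put $\rho=-\log\|s\|^2$, where $s$ is the defining section. On $\cS^m\setminus D_\w$ this function is proper, bounded below, and strictly plurisubharmonic on the fibres.

\begin{Lem}\label{inflate}
Let $\Omega$ be a transport form on $\cS^m\setminus D_\w$, and $K$ a compact subset. One can add an exact form vanishing near $K$ so as to obtain a transport form whose transport is everywhere defined.

This can be done smoothly in compact families, in which $j_t$ and $\w$ may vary. One can also require transport to be everywhere defined for the restriction to $\cS^{m-r}\setminus D_\w$, where the added points $z_i$ lie outside $\w$.
\end{Lem}

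\begin{proof}
Choose a vector field $Z_0$ on the compact manifold $\cS^m$, with $dt(Z_0)=1$, tangent to all the $D_w$ and $D_{z_i}$. Then $d\rho(Z_0)$ is bounded. Let $\vartheta$ be the one-form which is $d^c\rho$ on the fibres and vanishes on $Z_0$. Put
\[\Omega_h=\Omega+d(h(\rho)\vartheta),\]
where $h,h'\geq0$ and $h$ vanishes near $\rho(K)$. This is a transport form. Write its horizontal field as $Z=Z_0+v$. The equation $\Omega_h(Z,Jv)=0$ reads
\[ \Omega(Z_0+v,Jv)+h\,d\vartheta(Z_0+v,Jv)
 +h'\big(d\rho(Z)\,d\rho(v)+\vartheta(v)^2\big)=0. \]
Each of $\Omega(Z_0+v,Jv)$ and $d\vartheta(Z_0+v,Jv)$ is a positive-definite quadratic form in $v$ plus a linear term. Hence both are at least $-M(\rho)$, for a positive continuous function $M$ independent of $h$. Choose $h$ so that $h'\geq(1+h)M$ for large $\rho$. Outside a compact set we then have
\[d\rho(Z)\big(d\rho(Z)-d\rho(Z_0)\big)\leq1.\]
Thus $d\rho(Z)$ is bounded, and no flow line escapes.

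One function $M$ serves for a whole compact family. Since $Z_0$ is tangent to $\cS^{m-r}$, the same calculation applies to the restriction.
\end{proof}

\section{Floer homology away from the basepoints}\label{floer}

Let $\w\neq\emptyset$ and $U=\sym^m(\Sigma\setminus\w)$. The class $\eta$ vanishes on $U$, and $\theta$ vanishes on spheres.

\begin{Defn}
A {\bf pair} consists of two triples $(j_i,\omega_i,L_i)$, $i=0,1$, such that
\begin{itemize}
\item $\omega_i$ is a symplectic form on $U$ taming the complex structure induced by $j_i$, and $[\omega_0]=[\omega_1]$ is a non-negative multiple of $\theta$;
\item $L_i\subset U$ is an $\omega_i$-Lagrangian torus;
\item the maps $H_1(L_i)\to H_1(U)$ are injective, and their images meet in an infinite cyclic group.
\end{itemize}
The pair is {\bf level} if $(j_0,\omega_0)=(j_1,\omega_1)$. A {\bf bridge} is a path from $j_0$ to $j_1$, with a transport form on $\cS^m\setminus D_\w$ restricting to $\omega_0$ and $\omega_1$. The pair is {\bf separable} if some bridge transports $L_1$ back to a torus disjoint from $L_0$.
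\end{Defn}

In a \emph{deformation} of pairs all the data may vary smoothly, including $\w$ and the multiple of $\theta$.

\subsection{Invariance}
We define the rank of a level pair by Floer's construction \cite{Flo}. Use tame almost complex structures which are standard outside a compact set. The maximum principle for $\rho$ confines the holomorphic strips. There is no bubbling, because $\pi_2(U)\to\pi_2(U,L_i)$ is onto and spheres have zero area.

Fix $\xi\in H^1(L_0;\Z)$, non-zero on the common cyclic group. A loop of paths from $L_0$ to $L_1$ is an annulus. If $\xi$ vanishes on its $L_0$-boundary, then both boundary loops are contractible in their tori, so its area is zero. On each component of the path space, therefore, the area of loops equals $a\xi$ for a real constant $a$.

Represent $\xi$ by a cocycle, and count each strip with weight $T^k$, where $k$ is the value on its $L_0$-boundary. By Gromov compactness, the entries of the differential lie in
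\[\F((T)),\qquad \F[T^{\pm1}],\qquad \F((T^{-1}))\]
when $a>0$, $a=0$, $a<0$ respectively. In the middle case we extend scalars to $\F(T)$. The {\bf rank} is the dimension of the homology, summed over the components. The usual continuation maps show that it is independent of the almost complex structure, and of the compactly supported Hamiltonian perturbation used to make the tori transverse.

\begin{Lem}\label{constant}
The rank is constant in a deformation of level pairs.
\end{Lem}

\begin{proof}
We prove that it is locally constant in the parameter $s$. Near $s=s_0$, perturb the tori to be transverse, and identify the manifolds $U$ so that both tori are independent of $s$. Take regular almost complex structures at $s_0$. Choose $R$ so that they are standard on $\{\rho\geq R\}$, and so that this set misses the tori.

For nearby $s$, keep the same structures on $\{\rho\leq R+1\}$, and interpolate to the new standard structure on $\{\rho\geq R+2\}$. Taming and strict plurisubharmonicity are open conditions on compact sets. So these structures are allowed, and they have exactly the same holomorphic strips. The matrix of the differential is unchanged. On the finitely many components containing generators, the coefficient field can change only if $a=0$ at $s_0$. It then changes by a field extension, which does not affect dimensions.
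\end{proof}

\begin{Prop}\label{separable}
A level pair which is a deformation of a separable pair has rank zero.
\end{Prop}

\begin{proof}
Let $s\in[0,1]$ parametrise the deformation, starting at the separable pair. We first choose bridges depending smoothly on $s$. The paths $j_{s,t}$ exist because the space of complex structures is contractible. As $t$ increases, interpolate linearly from $\omega_0$ to the restriction of a K\"ahler form on $\sym^m(\Sigma)$, continue through such forms while the complex structure moves, and then interpolate to $\omega_1$. We can keep the cohomology class on $U$ fixed throughout, so these paths extend to transport forms. Bridges with a given path and given end forms make up a convex set. We may therefore start at the separating bridge and finish at the constant one.

Inflate the family by Lemma \ref{inflate}, away from all the tori and from the traces of $L_1$ at $s=0,1$. Transporting $L_1$ back to $t=0$ gives a deformation of level pairs. The first has disjoint tori. The last is the given level pair with an inflated form, and the inflation can be removed by linear interpolation. Now apply Lemma \ref{constant}.
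\end{proof}

\subsection{Heegaard tori}
We shall use two facts from the smoothing theory of Richberg and Varouchas \cite{Var}, which was applied in this setting in \cite[Section 7]{Pe3}.
\begin{itemize}
\item An area form $\sigma$ of total area one induces on $\sym^m(\Sigma,j)$ a current $\sigma^{(m)}$ in the class $\eta$, with continuous, strictly plurisubharmonic local potentials. Off the diagonal it is the product form.
\item On a compact complex manifold, a current with such potentials which is smooth near a compact set $K$ is cohomologous to a K\"ahler form agreeing with it near $K$.
\end{itemize}

Let $\boldsymbol\alpha$ and $\boldsymbol\beta$ each consist of $m$ disjoint curves in $\Sigma\setminus\w$. Suppose that every component of $\Sigma\setminus\boldsymbol\alpha$ and of $\Sigma\setminus\boldsymbol\beta$ meets $\w$. Deleting small discs about $\w$ gives a diagram for a balanced sutured manifold $(M,\gamma)$ \cite{Ju1}. The first homology groups of the product tori $\mathbb T_\alpha$ and $\mathbb T_\beta$ inject into $H_1(U)$, and their intersection is isomorphic to $H_2(M)$.

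Recall that $(M,\gamma)$ is \emph{taut} if $M$ is irreducible and $R(\gamma)=R_+\cup R_-$ is incompressible and norm-minimising in $H_2(M,\gamma)$.

\begin{Thm}[Juh\'asz]\label{juhasz}
The sutured Floer homology of a taut balanced sutured manifold is non-zero, with any rank one twisted coefficients over a field of characteristic two.
\end{Thm}

This is stated with constant coefficients in \cite[Theorem 1.4]{Ju2}. To see the twisted version, recall how that theorem is proved. A hierarchy reduces $(M,\gamma)$ to a product. At each stage, the proof of \cite[Theorem 1.3]{Ju2} identifies the complex of the decomposed manifold with a direct summand of the preceding complex. It does so by a map of nice Heegaard diagrams which matches the bigons and rectangles being counted. Rank one coefficients are multiplicative weights on domains, and these pull back under that map. A product has a diagram with a single generator, so its homology is non-zero for all weights.

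\begin{Prop}\label{heegaard}
Suppose that $(M,\gamma)$ is taut and $H_2(M)\cong\Z$. Then no pair whose tori are $\mathbb T_\alpha$ and $\mathbb T_\beta$ is a deformation of a separable pair.
\end{Prop}

\begin{proof}
For any complex structure, smoothing $\sigma^{(m)}$ gives a K\"ahler form in the class $\eta$ for which the product tori are Lagrangian. Interpolate linearly from $\omega_0$ and $\omega_1$ to such forms.

The taming symplectic forms in the class $\eta$ on $\sym^m(\Sigma)$ which vanish on $\mathbb T_\alpha$ make up a non-empty convex set. Any one of them can be carried to nearby data $(j,\bold\alpha)$ by a diffeomorphism close to the identity. By a partition of unity, every path of data $(j,\boldsymbol\alpha)$ is thus covered by a path of forms with prescribed ends. The same holds for $\boldsymbol\beta$.

So we can deform to a level pair whose diagram is transverse and admissible, and whose form is a smoothing of $\sigma^{(m)}$. Its Floer complex is the sutured Floer complex, twisted by $\xi$ (compare \cite{Pe3}). Its rank is non-zero by Theorem \ref{juhasz}. Proposition \ref{separable} now gives the result.
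\end{proof}

\section{Pairs of pants}\label{pants}

Assume $1\leq n\leq2g-3$. Write $\Sigma$ as the union of disjoint pairs of pants $P_1,\dots,P_{2g-2}$ and of annuli joining them. Identify each $P_i$ with a domain in $\C$ bounded by round circles, so small that $dd^c|x|^2$ has integral less than one over $P=\bigcup P_i$.

For $1\leq i\leq n$ we choose the following data.
\begin{itemize}
\item Pairs of pants $N_i\subset\mathrm{int}(P_i)$ and $N_i'\subset\mathrm{int}(P_{i+1})$, isotopic to $P_i$ and $P_{i+1}$. Put $N=\bigcup N_i$ and $N'=\bigcup N_i'$.
\item Round closed discs $B_i\subset\mathrm{int}(N_i)\setminus N'$ and $B_i'\subset\mathrm{int}(N_i')\setminus N$, with centres $z_i$ and $z_i'$.
\item Disjoint curves $a_i^\pm$, each crossing $B_i$ in one chord, such that $N_i$ is a regular neighbourhood of $a_i^+\cup B_i\cup a_i^-$. Choose $b_i^\pm\subset N_i'$ in the same way.
\item Three basepoints in each disc, one in each region cut out by the two chords.
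\end{itemize}

\subsection{The sutured manifold}
Let $\phi\in\diff^+(\Sigma)$ be the identity near all the discs. Consider the diagram $\mathcal H_\phi$ with $3n$ curves of each kind,
\[ \boldsymbol\alpha=\{a_i^\pm,\ \partial B_i'\},\qquad
   \boldsymbol\beta=\{\phi(b_i^\pm),\ \partial B_i\}. \]
Each component of the complement of either system contains a basepoint.

\begin{Lem}\label{manifold}
The diagram $\mathcal H_\phi$ presents $M=\Sigma\times[0,1]$, with
\[ R_+=\big(N\times\{0\}\big)\cup\big((\Sigma\setminus\phi N')\times\{1\}\big) \]
and with $R_-$ the rest of the boundary.
\end{Lem}

\begin{proof}
Over $B_i$ we drill three vertical holes, and attach a two-handle along $\partial B_i\times\{1\}$. This is the same as removing from $\Sigma\times[0,1]$ a neighbourhood of a boundary-parallel tripod, standing on the three basepoints in $\Sigma\times\{0\}$. The frontier of this neighbourhood is a pair of pants in $R_+$.

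Removing the tripod amounts to attaching two one-handles, whose co-cores stand on the segments joining adjacent basepoints. The curves $a_i^\pm$ each cross one of these segments once and miss the other. Their two-handles therefore cancel the one-handles. All this takes place in a collar of $N_i\times\{0\}$. Surgery along $a_i^\pm$ turns $N_i$, with its three holes, into three annuli of $R_-$, each joining a component of $\partial N_i$ to a suture. This gives the stated description at the bottom. The top is treated in the same way.
\end{proof}

The next proof uses the level-curve argument of Hartshorn \cite{Har}.

\begin{Lem}\label{taut}
If every curve of $\partial N$ is at distance greater than $6g$ from every curve of $\phi(\partial N')$ in the curve graph, then this sutured manifold is taut.
\end{Lem}

\begin{proof}
Irreducibility and incompressibility are clear. Both $R_+$ and $R_-$ have Euler characteristic $2-2g$ and represent
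\[[\Sigma]-[N\times\{0\}]-[\phi N'\times\{1\}]\in H_2(M,\gamma).\]
Let $S$ be an incompressible norm-minimising representative, without discs or spheres. We must show that $-\chi(S)\geq2g-2$. We know that $-\chi(S)\leq 2g-2$.

Suppose that a component $F$ of $S$ meets both ends of $M$. Make the height a Morse function on $F$, with distinct critical values. Every regular level separates the two ends, so contains a curve essential in $F$. By incompressibility this curve is essential in $\Sigma$. As $F$ is two-sided, the curves on the two sides of a critical level can be made disjoint in $\Sigma$. The essential level curves thus span a connected subgraph of the curve graph, joining $\partial N$ to $\phi(\partial N')$. But they are disjoint in $F$, so fall into at most $\max(1,3|\chi(F)|)<6g$ isotopy classes. This contradicts the hypothesis.

Hence $S=S_0\sqcup S_1$, where $S_1$ consists of the components meeting the top. For some integer $k$,
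\[ [S_0]=k[\Sigma]-[N\times\{0\}],\qquad
   [S_1]=(1-k)[\Sigma]-[\phi N'\times\{1\}]. \]
By Waldhausen \cite[Proposition 3.1, Corollary 3.2]{Wal}, each component of $S_i$ is parallel to a subsurface of $\Sigma\times\{i\}$. The boundary of that subsurface is parallel to sutures. Counting multiplicities over the pants and over their complement gives
\begin{align*}
-\chi(S_0)&\geq|k-1|\,n+|k|(2g-2-n),\\
-\chi(S_1)&\geq|k|\,n+|k-1|(2g-2-n).
\end{align*}
The right-hand sides add up to $(|k|+|k-1|)(2g-2)\geq2g-2$.
\end{proof}

\subsection{Squeezing the basepoints together}
Lemma \ref{lift} requires circles which are small relative to a symplectic form fixed in advance. Two curves have to pass through each circle, so their product comes close to the diagonal, where a smooth form is not a product. The following model corrects for this.

Write points of $\sym^2(\C)$ as $\{u+v,u-v\}$, so that $u$ and $v^2$ are coordinates. Let $f$ be a smooth, even, convex function with $f''(0)>0$ and $f(t)=|t|$ for $|t|\geq1$. Put
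\[ \omega_\delta=dd^c\big(2|u|^2+2\delta^2f(|v|^2/\delta^2)\big). \]
This is a K\"ahler form, equal to the product form where $|v|\geq\delta$. As $\delta\to0$, its potential converges uniformly to the product potential. On bounded sets it stays above a fixed K\"ahler form.

There is a radial homeomorphism $\upsilon$ of $\C$, smooth away from $0$ and equal to the identity where $|v|\geq\delta$, defined by
\[|\upsilon(v)|^2\,f'\big(|\upsilon(v)|^2/\delta^2\big)=|v|^2.\]
Off the diagonal, the map $\Upsilon\{u\pm v\}=\{u\pm\upsilon(v)\}$ is a symplectomorphism from the product form to $\omega_\delta$.

Consider one of our pairs of pants, with its disc $B=\{|x|\leq r\}$. For $0<\epsilon\leq r/4$, choose a smooth family of disjoint curves $a^\pm_\epsilon$ which meet $B$ in the chords $\im x=\pm\epsilon$. We take them to lie in a fixed compact subset of the interior of the pants, and to be the original curves when $\epsilon=r/4$. Put
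\[T_\epsilon=\Upsilon(a_\epsilon^++a_\epsilon^-).\]

\begin{Lem}\label{squeeze}
Fix $\delta$ sufficiently small. Then $T_\epsilon$ is an isotopy of $\omega_\delta$-Lagrangian tori in the symmetric square of the pants, and $T_{r/4}$ is the product torus. There is a smooth function $\epsilon^*\in(\epsilon,r/2]$ of $\epsilon$, tending to $0$ with $\epsilon$, such that $T_\epsilon$ misses $D_w$ for $w=0,\pm\mathrm i\epsilon^*$.
\end{Lem}

\begin{proof}
The first assertions hold because $\Upsilon$ moves points by at most $\delta$, and only where $|v|<\delta$. Take $\delta<r/4$, and choose
\[\epsilon^*>\sup\{\im\upsilon(v):\im v=\epsilon\}.\]
The supremum is at most $r/4$. It tends to zero with $\epsilon$, since $\upsilon$ is uniformly continuous and preserves $\R$.

A pair with $|v|\geq\delta$ is not moved, so contains no basepoint. Suppose that $|v|<\delta$ and one of $u\pm\upsilon(v)$ is a basepoint. Then both points $u\pm v$ lie in $B$, so $u$ is real and $|\im v|=\epsilon$. This gives $0<|\im(u\pm\upsilon(v))|<\epsilon^*$, a contradiction.
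\end{proof}

We denote the resulting tori by $T_{i,\epsilon}\subset\sym^2(N_i)$ and $T'_{i,\epsilon}\subset\sym^2(N_i')$.

\subsection{The K\"ahler form}
In $\sym^{3n}(\Sigma)$, consider the sets
\[ \mathcal A=\sum_i\sym^2(N_i)+\sum_iB_i',\qquad
   \mathcal B=\sum_i\sym^2(N_i')+\sum_iB_i. \]
Each is the product of its summands. They are disjoint, since their divisors have respectively two points and one point in $P_1$.

\begin{Lem}\label{form}
Given $\lambda\geq0$, there are a complex structure $j$ extending the one on $P$, an arbitrarily small $\delta$, and a K\"ahler form $\omega$ on $\sym^{3n}(\Sigma,j)$ in the class $\eta+\lambda\theta$, with the following property. Near $\mathcal A\cup\mathcal B$, the form $\omega$ is the product $\omega_{\mathrm{mod}}$ of copies of $\omega_\delta$ and $dd^c|x|^2$.
\end{Lem}

\begin{proof}
Join the $P_i$ by flat necks of circumference one and length $\ell$. We claim that the harmonic representative of $\theta$, pulled back from the Jacobian, has a potential on $\sym^{3n}(\mathrm{int}\,P)$ which tends to zero locally uniformly as $\ell\to\infty$.

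The harmonic one-forms on $\Sigma$ which are exact on $P$ form a Lagrangian subspace of $H^1(\Sigma;\R)$. Take an $L^2$-orthonormal basis. On $P$ write its members as $dy_k$, where $y_k$ has mean zero on each $P_i$. These forms and their Hodge duals form a symplectic basis. Hence
\[ \theta=\tfrac12\,dd^c\sum_kY_k^2,\qquad
   Y_k\Big(\sum_l x_l\Big)=\sum_ly_k(x_l). \]
Fix $k$, and let $E\leq1$ be the energy of $y_k$ on $P$. For each neck, record the average integral of the form along its generating segments, and the difference between the averages of $y_k$ on its two ends. This gives vectors $p$ and $q$ indexed by the necks. The trace and Poincar\'e inequalities on $P$ bound $|q|$ independently of $\ell$.

Our form is cohomologous to the $L^2$ form which is zero on $P$ and has constant slopes $(p-q)/\ell$ along the necks. Harmonic forms minimise energy, so
\[ E+|p|^2/\ell\leq1\leq|p-q|^2/\ell. \]
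It follows that $E=O(\ell^{-1/2})$. Interior estimates for the harmonic functions $y_k$ prove the claim.

Fix a small neighbourhood $O$ of $\mathcal A\cup\mathcal B$. Let $\chi$ be a smooth function on $O$, equal to $1$ near $\mathcal A\cup\mathcal B$ and to $-1$ outside a compact subset. Choose $c>0$ so that $\omega_{\mathrm{mod}}+2c\,dd^c\chi$ is K\"ahler for all small $\delta$. Extend $dd^c|x|^2$ to an area form $\sigma$ of total area one. For $\ell$ large and $\delta$ small, the claim gives
\[ \omega_{\mathrm{mod}}=\sigma^{(3n)}+\lambda\theta+dd^c\psi
   \quad\text{on } O,\qquad |\psi|<c. \]
Extend $\psi'=\max(\psi+2c\chi,0)$ by zero. The current $\sigma^{(3n)}+\lambda\theta+dd^c\psi'$ has continuous, strictly plurisubharmonic local potentials, and equals $\omega_{\mathrm{mod}}$ near $\mathcal A\cup\mathcal B$. Smooth it away from that set.
\end{proof}

\subsection{Proof of Theorem A}
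Suppose that $\ker\kappa_{n,\lambda}$ is non-trivial. It acts trivially on $H_1(\sym^n(\Sigma))=H_1(\Sigma)$, so it is a torsion-free, infinite normal subgroup of $\Gamma_g$. Such a subgroup contains a pseudo-Anosov class \cite{Iva}, and that class has positive translation length on the curve graph \cite{MM}. Let $\phi$ represent a high power of it, and arrange that $\phi$ is the identity near the discs. By Lemmas \ref{manifold} and \ref{taut}, the diagram $\mathcal H_\phi$ presents a taut sutured manifold with $H_2\cong\Z$. We shall contradict Proposition \ref{heegaard}.

\medskip\noindent{\bf Step 1.}
Take $(j,\omega)$ from Lemma \ref{form}. Join it to $(\phi_*j,\phi_*\omega)$ through K\"ahler forms in the same class, and extend this path to a transport form $\Omega$ on $\cS^{3n}$. We have inclusions
\[\cS^n\subset\cS^{2n}\subset\cS^{3n},\]
given by adding first $\sum z_i'$ and then $\sum z_i$. They commute with $\phi$.

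The restricted path on $\cS^n$ computes $\kappa_{n,\lambda}(\phi)$, which is trivial. So this path has an extension to a transport form whose time-one transport is $\phi$ itself. That form differs from $\Omega|\cS^n$ by $\beta_t\wedge dt$, with $\beta_t$ closed. The inclusion of fibres induces an isomorphism on $H^1$, so $\beta_t$ extends to a family of closed forms on the fibres of $\cS^{3n}$. We may therefore assume that the time-one transport of $\Omega|\cS^n$ is $\phi$.

The sets $K=\sum N_i$ and $K'=\sum N_i'$ in $\sym^n(\Sigma)$ are disjoint, as one sees by counting points in $P_1$. Thus $K$ is transported to a set disjoint from $\phi K'$.

\medskip\noindent{\bf Step 2.}
In the last fibre of $\cS^{2n}$, the compact set $\phi(\sum\sym^2(N_i'))$ meets $\cS^n$ precisely in $\phi K'$. Apply Lemma \ref{lift} to $K$ and the points $z_i'$, and extend the function $H$ to $\cS^{3n}$. We obtain circles $c_i'\subset B_i'$, and a modified form $\Omega$, such that $\Omega|\cS^{2n}$ transports
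\[A=K+\sum c_i'\]
off $\phi(\sum\sym^2(N_i'))$, with trace disjoint from the $D_{z_i'}$.

Now choose $\epsilon'$, and let $\w'$ be the set of basepoints supplied by Lemma \ref{squeeze} in the discs $B_i'$. We take $\epsilon'$ so small that these points lie inside the circles $c_i'$ and $D_{\w'}$ misses the trace of $A$. Put $T'=\phi(\sum T'_{i,\epsilon'})$.

\medskip\noindent{\bf Step 3.}
The following compact sets miss $D_{\w'}$: the trace of $A$; the set
\[A^+=\sum\sym^2(N_i)+\sum c_i'\]
in the first fibre of $\cS^{3n}$; and the set $T'+\sum B_i$ in the last fibre. Inflate $\Omega$ on $\cS^{3n}\setminus D_{\w'}$ away from these sets, so that transport in $\cS^{2n}\setminus D_{\w'}$ is everywhere defined. This transport still carries $A$ off $T'$. Its inverse therefore carries $T'$ off $A$.

\medskip\noindent{\bf Step 4.}
We have $A^+\cap\cS^{2n}=A$. Apply Lemma \ref{lift} backwards in time to $T'$ and the points $z_i$, with $W=\cS^{3n}\setminus D_{\w'}$. This gives circles $c_i\subset B_i$ such that
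\[L_1=T'+\sum c_i\]
is transported off $A^+$, with trace disjoint from $D_{\w'}$ and from the $D_{z_i}$.

Finally choose $\epsilon$ so small that the corresponding basepoints in the discs $B_i$ lie inside the $c_i$, and their divisors miss this trace. Let $\w$ be the set of all $6n$ basepoints, and put
\[L_0=\sum T_{i,\epsilon}+\sum c_i'\subset A^+.\]
Both tori miss $D_\w$. They lie in $\mathcal A$ and $\phi\mathcal B$ respectively, where the end forms have not been inflated, so they are Lagrangian. The restriction of our transport form to $\cS^{3n}\setminus D_\w$ carries $L_1$ back to a torus disjoint from $L_0$.

\medskip\noindent{\bf Step 5.}
Remove the inflation from the two end forms by linear interpolation. Enlarge the circles to $\partial B_i$ and $\partial B_i'$. Then increase $\epsilon$ and $\epsilon'$ to their maximal values, moving the basepoints as in Lemma \ref{squeeze}. Throughout, the tori remain Lagrangian and disjoint from $D_\w$. At the end they are the Heegaard tori of $\mathcal H_\phi$.

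In particular, the homological condition in the definition of a pair holds throughout. We have deformed a separable pair to one which is forbidden by Proposition \ref{heegaard}. This proves Theorem A. \qed

\section{Non-trivial kernels}\label{kernels}

\subsection{Separating twists}
The next proposition is half of Theorem B. We fill in a degenerating family of symmetric products, using their classical description as spaces of line bundles with a section \cite{ACGH}.

\begin{Prop}
If $n\geq2g-2$ and $\lambda>0$, every separating Dehn twist lies in $\ker\kappa_{n,\lambda}$.
\end{Prop}

\begin{proof}
Realise the twist as the monodromy of a family of curves $C_t$ over a disc. The central fibre has two smooth components, of genera $g_1$ and $g_2$, meeting in one node. Write $n=n_1+n_2$ with $n_i\geq2g_i-1$. Line bundles of degree $n$, with bidegree $(n_1,n_2)$ on $C_0$, form a smooth proper family $\mathcal J$ over the disc. Let $\mathcal L$ be the Poincar\'e bundle, normalised along a section. Put
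\[\mathcal P=\{(L,[s]): L\in\mathcal J_t,\ 0\neq s\in H^0(C_t,L)\}.\]
For $t\neq0$ its fibre is $\sym^n(C_t)$.

Choose a relative divisor $E$, supported in the smooth locus, such that all the groups $H^1(L(E))$ vanish. Inside the projective bundle with fibres $\mathbb PH^0(L(E))$, the space $\mathcal P$ is cut out by evaluation on $E$. At fixed $t$, the derivative of this equation has the same cokernel as $s\colon H^1(\mathcal O)\to H^1(L)$. This vanishes exactly when
\[s\colon H^0(\omega_{C_t}\otimes L^{-1})\to H^0(\omega_{C_t})\]
is injective. For $t\neq0$ that is clear. On $C_0$, the bundle $\omega_{C_0}\otimes L^{-1}$ has degree $2g_i-1-n_i\leq0$ on each component. A non-zero section therefore vanishes nowhere, and the map is again injective. So $\mathcal P$ is smooth and proper over the disc.

The class $\eta$ extends as $c_1(\mathcal O(1))$, and $\theta$ extends as the pullback of a polarisation of $\mathcal J$. Hence $\eta+\Lambda\theta$ is ample on $\mathcal P_0$ for large $\Lambda$. Moreover, $\eta$ is nef there. Indeed, given an irreducible curve in $\mathcal P_0$, choose a smooth point $x\in C_0$ at which its generic section is non-zero. Evaluation at $x$ gives a section of $\mathcal O(1)\otimes\mathcal L_x$ which does not vanish identically on the curve, and $c_1(\mathcal L_x)=0$ because $C_0$ is connected.

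It follows that $\eta+\lambda\theta$ is K\"ahler on $\mathcal P_0$ for every $\lambda>0$. Our bundle of symplectic manifolds thus extends over a disc, and its monodromy is trivial.
\end{proof}

\begin{proof}[Proof of Theorem B]
It remains to show that a class $\phi\in\ker\kappa_{n,\lambda}$ lies in $\mathcal K_g$. It acts trivially on $H=H_1(\Sigma;\Z)$. Let $Y$ be its mapping torus. After choosing lifts of the classes in $H^1(\Sigma)$ to $Y$, the triple cup product defines an element of $\Lambda^3H$. Its image in the torsion-free group $\Lambda^3H/H$ is Johnson's invariant, where $H$ is embedded by wedge product with the intersection form. This invariant vanishes precisely on $\mathcal K_g$ \cite{Jo1,Jo2}.

Take $\phi$ to be the identity on a disc. Adding $n-1$ distinct points of this disc embeds $Y$ in its relative symmetric product $Y^{[n]}$. The image is dual to $\hat\eta^{n-1}$, for a class $\hat\eta$ extending $\eta$.

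By hypothesis $Y^{[n]}\cong S^1\times\sym^n(\Sigma)$. Write $\hat\eta=\eta+dt\wedge b$ in this trivialisation, and lift classes $a_i\in H^1(\Sigma)=H^1(\sym^n(\Sigma))$ by means of it. Then
\[ \int_Ya_1a_2a_3=\pm(n-1)\int_{\sym^2(\Sigma)}a_1a_2a_3\,b. \]
Pulling back to $\Sigma^2$ shows that the last integral is the sum of $(a_1\cdot a_2)(a_3\cdot b)$ over cyclic permutations of the $a_i$. So the triple product lies in $H$, and Johnson's invariant vanishes.
\end{proof}

\subsection{Smooth isotopy}
\begin{proof}[Proof of Theorem C]
Let $\pi=\pi_1(\Sigma)$. Let $G$ be the group of based mapping classes acting trivially on $\pi/\pi''$, where $\pi''$ is the second derived subgroup. Suzuki \cite{Suz} found a non-trivial element in the kernel of the Magnus representation of the one-holed surface of genus two. Its extension by the identity lies in $G$ and is non-trivial in $\Gamma_g$. The image of $G$ in $\Gamma_g$ is therefore an infinite normal subgroup, and contains a non-abelian free group \cite{Iva}. It suffices to prove that $G$ has solvable image in $\pi_0\diff(X)$, where $X=\sym^n(\Sigma)$.

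Let $\widetilde\Sigma$ be the universal abelian cover, and put $R=\Z[H]$. Give $\Sigma$ its standard cell structure. An element of $G$ has a cellular representative with trivial abelianised Fox Jacobian. This acts as the identity on the cellular chains of $\widetilde\Sigma$ in degrees zero and one. It does so in degree two as well, because the boundary map from that degree is injective.

The universal cover of $X$ is
\[\widetilde X=\widetilde\Sigma^n\big/\big(\ker(H^n\to H)\rtimes S_n\big).\]
Its homology is thus computed by applying $\sym^n_R$ levelwise to the simplicial $R$-module of singular chains on $\widetilde\Sigma$. A levelwise functor preserves chain homotopy \cite{Dol}, so $G$ acts trivially on $H_*(\widetilde X;\Z)$.

It follows that $G$ acts nilpotently on each homotopy group of $X$. A group of based self-equivalences of a finite complex with this property is nilpotent \cite{DZ}. Finally, since $\dim X\geq6$, the homotopically trivial classes in $\pi_0\diff(X)$ form a solvable group. Indeed, the surgery exact sequence for $X\times[0,1]$ shows that this group is metabelian modulo pseudo-isotopy, and the group of components of the pseudo-isotopy space is abelian (see \cite{Hat}). Hence the image of $G$ is solvable.
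\end{proof}

\end{document}
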